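\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mmod}[1]{\,\,(\mathrm{mod}\,\,#1)}
\def\bfu{{\mathbf u}}\def\bfv{{\mathbf v}}\def\bfx{{\mathbf x}}
\def\bfy{{\mathbf y}}\def\bfz{{\mathbf z}}
\def\bfalp{{\boldsymbol\alpha}}\def\bfphi{{\boldsymbol\varphi}}
\def\bfpsi{{\boldsymbol\psi}}\def\bfxi{{\boldsymbol\xi}}
\def\dbF{{\mathbb F}}\def\dbQ{{\mathbb Q}}\def\dbR{{\mathbb R}}
\def\dbZ{{\mathbb Z}}
\def\calA{{\mathcal A}}\def\calR{{\mathcal R}}
\def\gra{{\mathfrak a}}
\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}

\begin{document}
\title[Quotients of square functions]{Quotients of square functions and
relatives of Vinogradov's mean value theorem}
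\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Wooley's theorem that, for polynomials
$\varphi_1,\ldots,\varphi_k\in\dbZ[t]$ with non-zero Wronskian and for
$0<s\le k(k+1)/2$,
$$\int_{[0,1)^k}\Bigl|\sum_{|n|\le X}\gra_ne(\alpha_1\varphi_1(n)+\ldots
+\alpha_k\varphi_k(n))\Bigr|^{2s}\d\bfalp\ll X^\eps
\Bigl(\sum_{|n|\le X}|\gra_n|^2\Bigr)^s.$$
This contains the main conjecture in Vinogradov's mean value theorem. The proof
uses no induction on $k$. It rests on one exact identity, in which square
functions appear in a denominator, and which follows from the orthogonality of
characters of finite groups. The resulting bound is uniform in the coefficients
of the polynomials, and holds with $\exp(c\log X/\log\log X)$ in place of
$X^\eps$.
\end{abstract}
\maketitle

\section{Introduction}
The main conjecture in Vinogradov's mean value theorem was proved by Wooley
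\cite{Woo2016} in degree three, and by Bourgain, Demeter and Guth \cite{BDG2016}
in all higher degrees. Wooley \cite{Woo2019} then found a second proof, by nested
efficient congruencing, that applies to general systems of polynomials. Both
\cite{BDG2016} and \cite{Woo2019} reach the theorem for $k$ equations through a
strengthened form of it for each smaller number of equations. We show in this
paper that the nesting can be dispensed with. Our proof is self-contained, and
its only induction is on the length of the exponential sum.

Let $\bfphi=(\varphi_1,\ldots,\varphi_k)$ be a $k$-tuple of polynomials in
$\dbZ[t]$, regarded as a column vector. Its Wronskian is the polynomial
$$W(t;\bfphi)=\det\bigl(\bfphi'(t),\bfphi''(t),\ldots,\bfphi^{(k)}(t)\bigr).$$
With $e(z)=e^{2\pi iz}$, the result to be proved is the following.

\begin{theorem}\label{theorem1.1}
Let $\varphi_1,\ldots,\varphi_k\in\dbZ[t]$ have degree at most $d$, and assume
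that $W(t;\bfphi)$ is not the zero polynomial. Let $s$, $\eps$ and $X$ be real
numbers with $0<s\le k(k+1)/2$, $\eps>0$ and $X\ge1$. Then every complex sequence
$(\gra_n)$ satisfies
\begin{equation}\label{1.1}
\int_{[0,1)^k}\biggl|\sum_{|n|\le X}\gra_ne(\bfalp\cdot\bfphi(n))\biggr|^{2s}
\d\bfalp\ll_{d,\eps}X^\eps\biggl(\sum_{|n|\le X}|\gra_n|^2\biggr)^s.
\end{equation}
In particular,
\begin{equation}\label{1.2}
\int_{[0,1)^k}\biggl|\sum_{1\le n\le X}e(\bfalp\cdot\bfphi(n))\biggr|^{2s}
\d\bfalp\ll_{d,\eps}X^{s+\eps}.
\end{equation}
\end{theorem}

This is \cite[Theorem 1.1]{Woo2019}, except that the implicit constant there may
depend on the coefficients of $\bfphi$. Note that the hypotheses force $k\le d$.
The choice $\varphi_j(t)=t^j$, for which the Wronskian is $1!\,2!\cdots k!$, gives
the main conjecture. For $s>k(k+1)/2$ one estimates the surplus factors in the
integrand trivially.

\begin{corollary}\label{corollary1.2}
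For all $k\ge1$, $s>0$ and $\eps>0$,
$$\int_{[0,1)^k}\biggl|\sum_{1\le n\le X}e(\alpha_1n+\ldots+\alpha_kn^k)
\biggr|^{2s}\d\bfalp\ll_{k,\eps}X^\eps\bigl(X^s+X^{2s-k(k+1)/2}\bigr).$$
\end{corollary}

All constants in our argument are explicit, and a different choice of one
parameter at the end yields a sharper statement.

\begin{theorem}\label{theorem1.3}
There is a number $c=c(d)$ such that, for $X\ge3$, the estimate \eqref{1.1} holds
with implicit constant $1$ and with $\exp(c\log X/\log\log X)$ in place of
$X^\eps$.
\end{theorem}

For $\bfphi=(t,t^2)$ this is a theorem of Bourgain \cite{Bou1993}, and in that
case the factor is now known to be of exact order $\log X$ (see Li and Yung
\cite{LY2026}, and the independent work of Deng, Fan, Guo, Guo and Luo described
there). Schippa \cite{Sch2023} has sharpened the factor $X^\eps$ in the cubic
case. We are not aware of an earlier bound of the strength of Theorem
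\ref{theorem1.3} for general $k$.

Simpler treatments have long been available in low degree, among them
Heath-Brown's account \cite{HB2022} of the cubic case. For general $k$, the
simplest proof known to us is that of Guo, Li, Yung and Zorin-Kranich
\cite{GLYZ2021}. They adapt Wooley's ideas to prove the decoupling inequality for
the moment curve in $\dbR^k$, which implies \eqref{1.1} when $\varphi_j(t)=t^j$.
We do not prove that real-variable inequality. Nor do we count as a
simplification the absence of their smooth weights, which any $p$-adic
transcription would remove. What such a transcription would retain are three
components common to \cite{GLYZ2021} and \cite{Woo2019}:
\begin{enumerate}
\item[(i)] an induction on $k$, whose hypothesis is a decoupling inequality or its
analogue for congruences, and which must be applied to perturbations of the
moment curve;
\item[(ii)] a family of auxiliary bilinear mean values, indexed by two scales and
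a degree, together with a system of H\"older inequalities relating them;
\item[(iii)] an iteration or limiting argument that extracts the theorem from this
system.
\end{enumerate}
None of these occurs below. The identity of Lemma \ref{lemma5.1} takes the place
of (i) and (ii). An observation about sequences of positive numbers, Lemma
\ref{lemma6.1}, takes the place of (iii), and leads to a linear recurrence
inequality for a single quantity. Moreover, general systems $\bfphi$ are treated
directly, with no reduction to a model system as in
\cite[\S\S11 and 12]{Woo2019}.

Several of our ingredients are borrowed. The use of translation invariance to
produce congruences modulo successive powers of a prime goes back to Linnik
\cite{Lin1943} and Karatsuba \cite{Kar1973}, and underlies efficient congruencing
\cite{Woo2012}. The closest antecedent of Lemma \ref{lemma5.1} is Wooley's
multigrade method \cite{Woo2015} (see also \cite{FW2014}), in which successively
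fewer of these congruences are applied, to higher moduli, to successively fewer
variables. General weights $\gra_n$ were brought into that circle of ideas in
\cite{Woo2017}. Lemma \ref{lemma4.1} is the broad--narrow argument of Bourgain and
Guth \cite{BG2011}, used $p$-adically in \cite{CHLMRY2022}. Square functions at
many scales are central to \cite{BD2015,BDG2016}. Comparing them pointwise, so as
to attach a scale to each point, is a feature of the high-low method of Guth,
Maldague and Wang \cite{GMW2024}, in whose $p$-adic form \cite{GLY2023,LY2026}
each square function is a local average of its predecessor. Working with a family
of systems closed under rescaling follows \cite[\S4]{Woo2019}, and for plane
curves uniformity in the coefficients was studied by Yang \cite{Yan2020}. The step
that we believe to be new is to divide by the square functions. The quotient so
formed has mean one for the same reason as does a likelihood ratio martingale in
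probability theory.

We explain the idea in \S2, on which nothing later depends. Notation and two
routine reductions are in \S3, and the variables are conditioned in \S4. The main
identity is proved in \S5, the scale at which to apply it is chosen in \S6, and
Theorems \ref{theorem1.1} and \ref{theorem1.3} are deduced in \S7.

We write $\oint F$ for $\int_{[0,1)^k}F(\bfalp)\d\bfalp$, and often suppress the
argument $\bfalp$. By H\"older's inequality, it suffices to prove both theorems
for the largest permitted value of $s$. From now on, therefore,
\begin{equation}\label{1.3}
s=1+2+\ldots+k.
\end{equation}

\section{An outline of the method}
Take $\varphi_j(t)=t^j$, and let $p$ be a large fixed prime. Write $f_h(\xi)$ for
the part of the exponential sum with $n\equiv\xi\mmod{p^h}$, and $S_h(\xi)$ for
the sum of $|f_h(\zeta)|^2$ over the classes $\zeta$ modulo $p^h$ that reduce to
$\xi$ modulo $p$. Suppose that $0,\xi_1,\ldots,\xi_k$ are distinct modulo $p$. In
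the mean value
$$\oint|f_b(0)|^{2s}\,|f_1(\xi_1)|^2\cdots|f_1(\xi_k)|^2,$$
the variables $x_i,y_i$ belonging to the last $k$ factors satisfy
$$\sum_{i=1}^k(x_i^j-y_i^j)\equiv0\mmod{p^{jb}}\quad(1\le j\le k).$$
Modulo $p^b$ we have $k$ congruences in $k$ pairs of variables, and they force
$x_i\equiv y_i\mmod{p^b}$. Each factor $|f_1(\xi_i)|^2$ may therefore be replaced
by $S_b(\xi_i)$. Modulo $p^{2b}$ only $k-1$ congruences remain, so there is one
pair too many. The multigrade method removes it by H\"older's inequality. We
instead cancel it. The function $S_b(\xi_1)$ has period $p^{-b}$ in each
coordinate, so it can be placed in the denominator at the outset without
disturbing the first step. The $k-1$ surviving factors then become
$S_{2b}(\xi_i)$, we cancel $S_{2b}(\xi_2)$ in the same way, and so on. After $k$
steps only $\oint|f_b(0)|^{2s}$ is left. This is the original mean value for a sum
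shorter by a factor $p^b$.

Think of $g$ as the common size of the $|f_1(\xi_i)|^2$, and let $T_h$ be the sum
of $S_h(\xi)$ over $\xi$. We wish to bound $\oint g^s$, and the argument above
controls
$$\oint\frac{g^k\,T_b^s}{T_bT_{2b}\cdots T_{kb}}.$$
If $T_h/g=\sigma^h$ for some $\sigma$, then by \eqref{1.3} this integrand is
exactly $g^s$. In general, for each $\bfalp$ there is a $b$ in a bounded range for
which either the integrand is at least $2^{-sb}g^s$, or simply $T_b\ge g$.
Shortening the sum by a factor $p^b$ thus costs a factor $C^b$, with $C$
independent of $p$. The theorem follows on taking $p$ large.

\section{Infrastructure and translation-dilation invariance}
Fix $k$ and $d$, put $m=kd$, and let $p$ be a prime with $p>2m$. Let $\Phi$ be the
set of all systems $\bfphi\in\dbZ[t]^k$ of degree at most $d$ with non-zero
Wronskian. This family is translation-dilation invariant: if $\bfphi\in\Phi$ and
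$q\ne0$ and $\xi$ are integers, then $\bfphi(qt+\xi)$ has Wronskian
$q^sW(qt+\xi;\bfphi)$, and so lies in $\Phi$. Put
$$f(\bfalp)=\sum_n\gra_ne(\bfalp\cdot\bfphi(n)).$$
For each integer $H\ge0$, let $D(H)$ be the supremum of $\oint|f|^{2s}$ over all
$\bfphi\in\Phi$ and all sequences $(\gra_n)$ supported on $0\le n<p^H$ with
$\sum|\gra_n|^2=1$. Cauchy's inequality gives
\begin{equation}\label{3.1}
D(H)\le p^{sH}.
\end{equation}
We begin by narrowing the range of the supremum.

\begin{lemma}\label{lemma3.1}
The value of $D(H)$ is unchanged if we require that $\gra_n>0$ for $0\le n<p^H$,
and that $W(t;\bfphi)$ be non-zero in $\dbF_p[t]$.
\end{lemma}

\begin{proof}
The integral $\oint|f|^{2s}$ is the sum of
$\prod_i\gra_{x_i}\overline{\gra}_{y_i}$ over the integral solutions of
\begin{equation}\label{3.2}
\sum_{i=1}^s\bigl(\bfphi(x_i)-\bfphi(y_i)\bigr)={\mathbf 0}.
\end{equation}
It does not decrease when $\gra_n$ is replaced by $|\gra_n|$, so by continuity the
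first requirement is harmless.

For the second, let $V$ be the $\dbQ$-span of the polynomials
$\varphi_j(t)-\varphi_j(0)$. It has dimension $k$, since $W(t;\bfphi)\ne0$. Let
$\psi_1,\ldots,\psi_k$ be a $\dbZ$-basis of $V\cap\dbZ[t]$. Replacing $\bfphi$ by
$\bfpsi$ does not alter the solutions of \eqref{3.2}. The $\psi_j$ are linearly
independent modulo $p$, for if $\sum c_j\psi_j\in p\dbZ[t]$ with $c_j\in\dbZ$, then
$\sum(c_j/p)\psi_j\in V\cap\dbZ[t]$, and $p$ divides each $c_j$. An invertible
linear substitution over $\dbF_p$ therefore turns them into monic polynomials of
distinct degrees $d_1,\ldots,d_k\in[1,d]$, and multiplies their Wronskian by a
non-zero constant. In the new Wronskian the coefficient of $t^{d_1+\ldots+d_k-s}$
is
$$\det\bigl(d_j(d_j-1)\cdots(d_j-i+1)\bigr)_{1\le i,j\le k}
=d_1\cdots d_k\prod_{i<j}(d_j-d_i),$$
which is non-zero in $\dbF_p$ because $p>d$.
\end{proof}

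Until the end of \S6 we fix $H\ge1$, together with $\bfphi$ and $(\gra_n)$ as in
the definition of $D(H)$ and subject to the requirements of Lemma \ref{lemma3.1}.
We abbreviate $W(t;\bfphi)$ to $W(t)$, and put
$$\calR=\{0\le\xi<p:\ p\nmid W(\xi)\}.$$
Since $\deg W<m$, fewer than $m$ residues lie outside $\calR$, and more than $m$
lie inside. For $h\ge1$, define
$$f_h(\bfalp;\xi)=\sum_{n\equiv\xi\mmod{p^h}}\gra_ne(\bfalp\cdot\bfphi(n)),$$
and introduce the square functions
$$S_h(\bfalp;\xi)=\sum_{\substack{0\le\zeta<p^h\\ \zeta\equiv\xi\mmod p}}
|f_h(\bfalp;\zeta)|^2\qquad\text{and}\qquad
T_h(\bfalp)=\sum_{\xi\in\calR}S_h(\bfalp;\xi).$$
When $\bfalp$ is suppressed, these are written $f_h(\xi)$, $S_h(\xi)$ and $T_h$.
By Cauchy's inequality,
\begin{equation}\label{3.3}
S_1(\xi)=|f_1(\xi)|^2\le p^hS_h(\xi).
\end{equation}
Each $f_1(\xi)$ is a trigonometric polynomial that is positive at
$\bfalp={\mathbf 0}$. Hence all the square functions are positive almost
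everywhere, and we may divide by them.

Restriction to a residue class shortens the sum, in the following sense.

\begin{lemma}\label{lemma3.2}
When $1\le h\le H$, we have
$$\sum_{0\le\xi<p^h}\Bigl(\oint|f_h(\xi)|^{2s}\Bigr)^{1/s}\le D(H-h)^{1/s}.$$
\end{lemma}

\begin{proof}
In $f_h(\xi)$ write $n=p^hy+\xi$, so that $0\le y<p^{H-h}$. As
$\bfphi(p^ht+\xi)\in\Phi$, the term indexed by $\xi$ is at most
$D(H-h)^{1/s}\sum_y\gra_{p^hy+\xi}^2$. Now sum over $\xi$.
\end{proof}

\section{The conditioning of the variables}
Let $g(\bfalp)$ be the $m$-th largest of the numbers $S_1(\bfalp;\xi)$ with
$\xi\in\calR$, counted with multiplicity. Then $g$ is continuous and almost
everywhere positive, and \eqref{3.3} shows that
\begin{equation}\label{4.1}
g\le p^hT_h\quad(h\ge1).
\end{equation}
Our first step is to pass from $f$ to $g$.

\begin{lemma}\label{lemma4.1}
We have
$$\oint|f|^{2s}\le(4m)^{2s}D(H-1)+(2p)^{2s}\oint g^s.$$
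\end{lemma}

\begin{proof}
Fewer than $2m$ residues $\xi$ modulo $p$ satisfy $|f_1(\xi)|^2>g$. Thus
$|f|\le2m\max_\xi|f_1(\xi)|+pg^{1/2}$, and so
$$|f|^{2s}\le(4m)^{2s}\sum_{0\le\xi<p}|f_1(\xi)|^{2s}+(2p)^{2s}g^s.$$
Since $s\ge1$, Lemma \ref{lemma3.2} implies that
$\sum_\xi\oint|f_1(\xi)|^{2s}\le D(H-1)$.
\end{proof}

The advantage of $g$ is that $m$ different residues satisfy $S_1(\xi)\ge g$, and
among so many we can find a non-singular configuration. We call
$\bfxi=(\xi_1,\ldots,\xi_k)$ \emph{transverse} to the integer $\eta$ if $p$ divides
none of the determinants
$$\Delta_r(\eta;\bfxi)=\det\bigl(\bfphi'(\eta),\ldots,\bfphi^{(r-1)}(\eta),
\bfphi'(\xi_r),\ldots,\bfphi'(\xi_k)\bigr)\quad(1\le r\le k).$$
When $r=1$ there are no columns involving $\eta$.

\begin{lemma}\label{lemma4.2}
Suppose that $p\nmid W(\eta)$, and let $\calA$ be a set of $m$ distinct residues
modulo $p$. Then some $\bfxi\in\calA^k$ is transverse to $\eta$.
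\end{lemma}

\begin{proof}
Regard $\Delta_r(\eta;\bfxi)$ as a polynomial in $\bfxi$ over $\dbF_p$. If we
differentiate it $i-1$ times with respect to $\xi_i$ for each $i\ge r$, and then
set every $\xi_i$ equal to $\eta$, we obtain $W(\eta)$. So it is not the zero
polynomial. The product $\Delta_1\cdots\Delta_k$ is therefore a non-zero polynomial
of degree at most $k(d-1)<m$ in each variable, and it cannot vanish on all of
$\calA^k$.
\end{proof}

\section{An exact congruencing identity}
We come to the heart of the proof.

\begin{lemma}\label{lemma5.1}
Let $b\ge1$, and suppose that $\bfxi$ is transverse to $\eta$. Then
$$\oint|f_b(\eta)|^{2s}\prod_{i=1}^k\frac{S_1(\xi_i)}{S_{ib}(\xi_i)}
=\oint|f_b(\eta)|^{2s}.$$
\end{lemma}

\begin{proof}
We shall show that, whenever $1\le r\le k$ and $1\le h\le rb$,
\begin{equation}\label{5.1}
\oint|f_b(\eta)|^{2s}\prod_{i=r}^k\frac{S_h(\xi_i)}{S_{ib}(\xi_i)}
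=\oint|f_b(\eta)|^{2s}\prod_{i=r}^k\frac{S_{rb}(\xi_i)}{S_{ib}(\xi_i)}.
\end{equation}
On the right, the factor with $i=r$ equals $1$. The lemma therefore follows by
applying \eqref{5.1} with $(r,h)=(1,1),(2,b),(3,2b),\ldots,(k,(k-1)b)$ in turn.

Put $q=p^{rb}$, and let $G$ be the group of those $\bfu\in(\dbZ/q\dbZ)^k$ for which
$$\bfu\cdot\bfphi^{(l)}(\eta)\equiv0\mmod q\quad(1\le l<r).$$
Consider the shift $\bfalp\mapsto\bfalp+\bfu/q$, with $\bfu\in G$. It leaves the
denominators in \eqref{5.1} unchanged, since $\bfphi(n)$ is constant modulo $q$ on
each class modulo $p^{ib}$ when $i\ge r$. It also leaves $|f_b(\eta)|$ unchanged.
Indeed, in the expansion
$$\bfu\cdot\bigl(\bfphi(\eta+p^by)-\bfphi(\eta)\bigr)
=\sum_{l\ge1}(p^by)^l\,\bfu\cdot\frac{\bfphi^{(l)}(\eta)}{l!}$$
the vectors $\bfphi^{(l)}(\eta)/l!$ are integral, so the terms with $l\ge r$ vanish
modulo $q$. Those with $l<r$ vanish because $\bfu\in G$ and $p\nmid l!$. The
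integrands are non-negative and the measure is shift-invariant, so on the left of
\eqref{5.1} we may replace $P(\bfalp)=\prod_{i=r}^kS_h(\bfalp;\xi_i)$ by its average
over these shifts. It thus suffices to prove that
\begin{equation}\label{5.2}
\frac1{|G|}\sum_{\bfu\in G}P(\bfalp+\bfu/q)=\prod_{i=r}^kS_{rb}(\bfalp;\xi_i).
\end{equation}

On multiplying out, we have
$$P(\bfalp)=\sum_{\bfx,\bfy}\Bigl(\prod_{i=r}^k\gra_{x_i}\gra_{y_i}\Bigr)
e(\bfalp\cdot\bfz),\qquad\text{where}\quad
\bfz=\sum_{i=r}^k\bigl(\bfphi(x_i)-\bfphi(y_i)\bigr),$$
and the sum is subject to $x_i\equiv\xi_i\mmod p$ and $x_i\equiv y_i\mmod{p^h}$ for
$r\le i\le k$. The average in \eqref{5.2} retains exactly those terms for which
$\bfu\cdot\bfz\equiv0\mmod q$ for every $\bfu\in G$. We claim that this happens if
and only if $x_i\equiv y_i\mmod q$ for $r\le i\le k$. Since $h\le rb$, this claim
gives \eqref{5.2}.

The sufficiency is clear. For the necessity, Taylor's formula gives
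$\bfphi(x_i)-\bfphi(y_i)=(x_i-y_i)\bfv_i$, with $\bfv_i\in\dbZ^k$ and
$\bfv_i\equiv\bfphi'(\xi_i)\mmod p$. As $p\nmid\Delta_r(\eta;\bfxi)$, the vectors
$$\bfphi'(\eta),\ldots,\bfphi^{(r-1)}(\eta),\bfv_r,\ldots,\bfv_k$$
form a basis of $(\dbZ/q\dbZ)^k$. The member $\bfu_i$ of the dual basis that
corresponds to $\bfv_i$ lies in $G$, and satisfies
$\bfu_i\cdot\bfz\equiv x_i-y_i\mmod q$. This proves the claim, and with it the
lemma.
\end{proof}

Next we sum over $\eta$. The outcome is conveniently expressed through the weight
$$w_b=1+\frac{g^k}{T_bT_{2b}\cdots T_{kb}}.$$

\begin{lemma}\label{lemma5.2}
When $1\le b\le H$, we have $\oint w_bT_b^s\le2p^kD(H-b)$.
\end{lemma}

\begin{proof}
Let $\eta$ satisfy $p\nmid W(\eta)$. For each $\bfalp$, Lemma \ref{lemma4.2}
supplies $\bfxi\in\calR^k$, transverse to $\eta$, with $S_1(\xi_i)\ge g$ for every
$i$. Since also $S_{ib}(\xi_i)\le T_{ib}$, we have almost everywhere
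$$w_b\le1+\sum_\bfxi\prod_{i=1}^k\frac{S_1(\xi_i)}{S_{ib}(\xi_i)},$$
the sum being over all $\bfxi\in\calR^k$ transverse to $\eta$. There are at most
$p^k$ terms, so Lemma \ref{lemma5.1} yields
$$\oint w_b|f_b(\eta)|^{2s}\le2p^k\oint|f_b(\eta)|^{2s}.$$
Now $T_b$ is the sum of $|f_b(\eta)|^2$ over those $\eta$ with $0\le\eta<p^b$ and
$p\nmid W(\eta)$. The triangle inequality in $L^s(w_b\d\bfalp)$ therefore gives
$$\Bigl(\oint w_bT_b^s\Bigr)^{1/s}\le(2p^k)^{1/s}\sum_{0\le\eta<p^b}
\Bigl(\oint|f_b(\eta)|^{2s}\Bigr)^{1/s},$$
and Lemma \ref{lemma3.2} completes the proof.
\end{proof}

\section{The choice of scale}
It remains to compare $g^s$ with $w_bT_b^s$, for a value of $b$ that may depend on
$\bfalp$. Put
$$L=\lceil\log_2p\rceil\qquad\text{and}\qquad B=Lk^L.$$

\begin{lemma}\label{lemma6.1}
Let $\lambda_1,\lambda_2,\ldots$ be real numbers with $\lambda_h\ge p^{-h}$. Then
there is an integer $b$ with $L\le b\le B$ such that
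$$\text{either}\quad\lambda_b\ge1\qquad\text{or}\qquad
\lambda_b\lambda_{2b}\cdots\lambda_{kb}\le(2^b\lambda_b)^s.$$
\end{lemma}

\begin{proof}
Write $\sigma(h)=\lambda_h^{1/h}$, so that $\sigma(h)\ge1/p$. If the second
inequality fails at $b$, then by \eqref{1.3} there is a $j$ with $1\le j\le k$ and
$\lambda_{jb}>(2^b\lambda_b)^j$, that is, $\sigma(jb)>2\sigma(b)$. Suppose that it
fails throughout $[L,B]$. Starting from $b=L$ and passing from $b$ to $jb$ a total
of $L$ times, we reach an integer $b\in[L,B]$ with $\sigma(b)>2^L/p\ge1$. The first
inequality holds for this $b$.
\end{proof}

\begin{lemma}\label{lemma6.2}
When $H\ge B$, we have
$$\oint g^s\le2p^k\sum_{b=L}^B2^{sb}D(H-b).$$
\end{lemma}

\begin{proof}
At each point where $g>0$, the bound \eqref{4.1} allows us to apply Lemma
\ref{lemma6.1} with $\lambda_h=T_h/g$. Its two alternatives read
$$g^s\le T_b^s\qquad\text{and}\qquad
g^s\le2^{sb}\,\frac{g^k\,T_b^s}{T_bT_{2b}\cdots T_{kb}}.$$
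Hence $g^s\le\sum_{b=L}^B2^{sb}w_bT_b^s$ almost everywhere. Now integrate and apply
Lemma \ref{lemma5.2}.
\end{proof}

\section{The proof of Theorems \ref{theorem1.1} and \ref{theorem1.3}}
We combine Lemmas \ref{lemma4.1} and \ref{lemma6.2}, and take the supremum over the
systems and sequences admitted by Lemma \ref{lemma3.1}. For $H\ge B$ this gives
$$D(H)\le(4m)^{2s}D(H-1)+\sum_{b=L}^B2^{2s+1}p^{2s+k}2^{sb}D(H-b).$$
In the sum we have $b\ge L\ge2$ and $p\le2^b$, so the coefficient of $D(H-b)$ is at
most $2^{7sb}$. Put $C=(12m)^{2s}$, a number independent of $p$. Then
$$D(H)\le\sum_{b=1}^BC^bD(H-b)\quad(H\ge B).$$
It follows that
\begin{equation}\label{7.1}
D(H)\le p^{sB}(2C)^H\quad(H\ge0).
\end{equation}
Indeed, this is implied by \eqref{3.1} when $H\le B$, and follows by induction for
larger $H$ because $\sum_{b\ge1}2^{-b}=1$.

Given $X\ge1$, take $H=\lceil\log(3X)/\log p\rceil$. Translation by
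$\lfloor X\rfloor$ preserves $\Phi$ and moves the integers $n$ with $|n|\le X$ into
$[0,p^H)$. By \eqref{7.1} and homogeneity, the left hand side of \eqref{1.1} is
therefore at most
\begin{equation}\label{7.2}
2Cp^{sB}(3X)^{\log(2C)/\log p}\biggl(\sum_{|n|\le X}|\gra_n|^2\biggr)^s.
\end{equation}
This holds for every prime $p>2m$, and it remains to choose one.

\begin{proof}[The proof of Theorem \ref{theorem1.1}]
Let $p$ be the least prime with $p>2m$ and $p^\eps\ge2C$. Then $p$ and $B$ are
bounded in terms of $d$ and $\eps$, and \eqref{7.2} gives \eqref{1.1}. The estimate
\eqref{1.2} is the case in which $(\gra_n)$ is the indicator function of $[1,X]$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{theorem1.3}]
We may suppose that $X$ is large in terms of $d$, since otherwise Cauchy's
inequality suffices. Put $Y=(\log X)^{1/(k+2)}$, and choose a prime $p$ with
$Y<p\le2Y$. As $B\le(2k)^L\le2^{kL}\le(2p)^k$, the logarithm of the factor in front
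of the sum in \eqref{7.2} is
\[
\ll_d p^{k+1}+\frac{\log X}{\log p}\ll_d\frac{\log X}{\log\log X}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bou1993}
J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice
subsets and applications to nonlinear evolution equations. I. Schr\"odinger
equations}, Geom. Funct. Anal. \textbf{3} (1993), 107--156.

\bibitem{BD2015}
J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture},
Ann. of Math. (2) \textbf{182} (2015), 351--389.

\bibitem{BDG2016}
J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in
Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2)
\textbf{184} (2016), 633--682.

\bibitem{BG2011}
J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on
multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

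\bibitem{CHLMRY2022}
B. Cook, K. Hughes, Z. K. Li, A. Mudgal, O. Robert and P.-L. Yung, \emph{A
decoupling interpretation of an old argument for Vinogradov's Mean Value Theorem},
arXiv:2207.01097.

\bibitem{FW2014}
K. B. Ford and T. D. Wooley, \emph{On Vinogradov's mean value theorem: strongly
diagonal behaviour via efficient congruencing}, Acta Math. \textbf{213} (2014),
199--236.

\bibitem{GLY2023}
S. Guo, Z. K. Li and P.-L. Yung, \emph{Improved discrete restriction for the
parabola}, Math. Res. Lett. \textbf{30} (2023), 1375--1409.

\bibitem{GLYZ2021}
S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, \emph{A short proof of $\ell^2$
decoupling for the moment curve}, Amer. J. Math. \textbf{143} (2021), 1983--1998;
arXiv:1912.09798.

\bibitem{GMW2024}
L. Guth, D. Maldague and H. Wang, \emph{Improved decoupling for the parabola},
J. Eur. Math. Soc. \textbf{26} (2024), 875--917.

\bibitem{HB2022}
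D. R. Heath-Brown, \emph{The cubic case of Vinogradov's mean value theorem},
Essent. Number Theory \textbf{1} (2022), 1--12.

\bibitem{Kar1973}
A. A. Karatsuba, \emph{The mean value of the modulus of a trigonometric sum}, Izv.
Akad. Nauk SSSR Ser. Mat. \textbf{37} (1973), 1203--1227.

\bibitem{LY2026}
Z. K. Li and P.-L. Yung, \emph{An improved high-low method for the parabola},
arXiv:2609.33949.

\bibitem{Lin1943}
Yu. V. Linnik, \emph{On Weyl's sums}, Mat. Sbornik N.S. \textbf{12} (1943), 28--39.

\bibitem{Sch2023}
R. Schippa, \emph{Improved decoupling for the moment curve in three dimensions},
preprint, 2023.

\bibitem{Woo2012}
T. D. Wooley, \emph{Vinogradov's mean value theorem via efficient congruencing},
Ann. of Math. (2) \textbf{175} (2012), 1575--1627.

\bibitem{Woo2015}
T. D. Wooley, \emph{Multigrade efficient congruencing and Vinogradov's mean value
theorem}, Proc. London Math. Soc. (3) \textbf{111} (2015), 519--560.

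\bibitem{Woo2016}
T. D. Wooley, \emph{The cubic case of the main conjecture in Vinogradov's mean
value theorem}, Adv. Math. \textbf{294} (2016), 532--561.

\bibitem{Woo2017}
T. D. Wooley, \emph{Discrete Fourier restriction via efficient congruencing},
Internat. Math. Res. Notices \textbf{2017} (2017), 1342--1389.

\bibitem{Woo2019}
T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's
mean value theorem}, Proc. London Math. Soc. (3) \textbf{118} (2019), 942--1016;
arXiv:1708.01220.

\bibitem{Yan2020}
T. Yang, \emph{Uniform $l^2$-decoupling in $\dbR^2$ for polynomials},
arXiv:2006.03135.

\end{thebibliography}
\end{document}
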